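\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\allowdisplaybreaks

\begin{document}

\title[Multiplicative functions in metric Diophantine approximation]{On multiplicative functions in metric Diophantine approximation: a Matom\"aki--Radziwi\l\l{} theorem for arbitrary sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(q_n)$ be any sequence of distinct positive integers, and let $f:\mathbb{N}\to[-1,1]$ be multiplicative. We prove that for almost all $\alpha>0$, the sum of $f(m)$ over the solutions $(m,n)$ of $|q_n\alpha-m|<\psi_n/2$ with $n\le N$ satisfies the expected asymptotic formula, provided that $0<\psi_n\le1$ and $\sum_{n\le N}\psi_n\ge\exp(\sqrt{\log N})$. No condition is imposed on the growth or the arithmetic structure of the denominators. As a special case of the result, the M\"obius function has mean zero along $\lfloor\alpha q_n\rfloor$ for almost all $\alpha$, and the largest prime factors of these numbers obey Dickman's law. The proof turns the asymptotic independence on average of the approximation sets into a mean value theorem for Dirichlet polynomials, which is then combined with the factorization method of Matom\"aki and Radziwi\l\l.
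\end{abstract}

\maketitle

\section{Introduction and statement of results}

A classical theorem of Weyl~\cite{weyl} says that for every sequence $(q_n)$ of distinct positive integers, the fractional parts of $q_n\alpha$ are uniformly distributed for almost all $\alpha$. Metric Diophantine approximation refines this by letting the target shrink. Fix a half-open interval $\cJ$ of length one, let $\psi_n\in(0,1]$, and consider the integer solutions $(m,n)$ of
\begin{equation}\label{ineq}
q_n\alpha-m\in\psi_n\cJ .
\end{equation}
For $\cJ=[-1/2,1/2)$ these are the good rational approximations $m/q_n$ to $\alpha$. For $\cJ=[0,1)$ and $\psi_n=1$ the condition reads $m=\lfloor\alpha q_n\rfloor$. The expected number of solutions with $n\le N$ is
$$
\Psi(N)=\sum_{n\le N}\psi_n .
$$
Duffin and Schaeffer~\cite{ds} showed that $\Psi(N)\to\infty$ does not guarantee infinitely many solutions. However, a mild lower bound for $\Psi(N)$ in terms of $N$ alone suffices, whatever the denominators are. This follows from bounds for GCD sums; see \cite[Chapter 3]{harman}, \cite{bs}, and the recent work of Hauke-Treuer and Munsch~\cite{hm}. For reduced fractions, there are infinitely many solutions as soon as their expected number diverges~\cite{km}, and the asymptotic formula holds as well~\cite{abh,kmy}.

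It is natural to ask whether the numerators $m$ in \eqref{ineq} also factorize like typical integers. Questions of this kind were studied systematically by Harman, both for approximation with restricted numerators and denominators \cite[Chapter 6]{harman} and for integer parts \cite[Chapter 8]{harman}. In particular, he determined when $\lfloor\alpha q_n\rfloor$ is prime infinitely often for almost all $\alpha$~\cite{harman97}; see also Rowe~\cite{rowe} for sums of two squares. Sums of arithmetic functions along $\lfloor\alpha n\rfloor$ are well understood~\cite{gn,tz}. The asymptotic formulas known to us in this area require either a special sequence of denominators, or a condition on $m$ that can be approximated by congruences. For a general sequence it appears to have been open even whether $\lfloor\alpha q_n\rfloor$ has an even number of prime factors half of the time.

We solve this problem for all multiplicative functions with values in $[-1,1]$. Write $M_f(x)=x^{-1}\sum_{m\le x}f(m)$, and put $f(m)=0$ for $m\le0$.

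\begin{thm}\label{th1}
Let $(q_n)$ be a sequence of distinct positive integers, and let $\psi_n\in(0,1]$ satisfy
\begin{equation}\label{growth}
\Psi(N)\ge\exp\big(\sqrt{\log N}\big)
\end{equation}
for all large $N$. Let $f:\mathbb{N}\to[-1,1]$ be multiplicative, and let $w_n\in\mathbb{C}$ with $|w_n|\le1$. Then for almost all $\alpha>0$,
$$
\sum_{n\le N}w_n\sum_{m:\ q_n\alpha-m\in\psi_n\cJ}f(m)=\sum_{n\le N}w_n\psi_nM_f(q_n)+o(\Psi(N))\qquad\text{as }N\to\infty .
$$
\end{thm}

Condition \eqref{growth} holds for $\psi_n=n^{-\theta}$ with any $0\le\theta<1$, while for $\theta>1$ there are almost surely only finitely many solutions. By the example of Duffin and Schaeffer it cannot be replaced by $\Psi(N)\to\infty$, although we do not claim that it is the weakest possible condition.

For integer parts, the sequence may consist of real numbers. Recall that $M(f)=\lim_{x\to\infty}M_f(x)$ exists by Wirsing's theorem~\cite{wirsing}.

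\begin{cor}\label{cor}
Let $(a_n)$ be positive reals with $\inf_n(a_{n+1}-a_n)>0$, and let $f$ and $(w_n)$ be as above. Then for almost all $\alpha>0$,
$$
\sum_{n\le N}w_n\big(f(\lfloor\alpha a_n\rfloor)-M(f)\big)=o(N).
$$
Moreover, for almost all $\alpha>0$ and all $u>1$, the set of $n$ for which $\lfloor\alpha a_n\rfloor$ has no prime factor above $a_n^{1/u}$ has density $\rho(u)$, where $\rho$ is Dickman's function.
\end{cor}

Thus the M\"obius function and the Liouville function $\lambda$ have mean zero along almost every dilate of every such sequence. The choice $w_n=\lambda(q_n)$ gives $\sum_{n\le N}\lambda(q_n)\lambda(\lfloor\alpha q_n\rfloor)=o(N)$ for almost all $\alpha$. For $q_n=n$, a logarithmically averaged form of this is known for every irrational $\alpha>0$; see~\cite{tw}. Our results give no asymptotic formula for numerators in a set of density zero, such as the primes.

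The difficulty is that the denominators can be very large and tightly clustered. If they form a run of consecutive integers, then $\lfloor\alpha q_n\rfloor$ is confined to a very short interval. The theorem of Matom\"aki and Radziwi\l\l{}~\cite{mr} deals with short intervals, and in~\cite{mr2} they obtained a power saving for the size of the exceptional set. We need a result of the same strength for an arbitrary finite set of denominators.

\begin{thm}\label{th2}
Let $\cI\subset(0,\infty)$ be a compact interval, and let $\eta>0$. Let $q_1,\dots,q_N$ be distinct positive integers, let $|w_n|\le1$, and assume \eqref{growth}. Let $f_n:\mathbb{N}\to[-1,1]$ be multiplicative functions such that $f_n$ depends only on $\lfloor\log_2q_n\rfloor$, and set
$$
S_n(\alpha)=\sum_{m:\ q_n\alpha-m\in\psi_n\cJ}f_n(m),\qquad Z_n(\alpha)=S_n(\alpha)-\psi_nM_{f_n}(q_n).
$$
Then
$$
\operatorname{meas}\Big\{\alpha\in\cI:\ \Big|\sum_{n\le N}w_nZ_n(\alpha)\Big|>\eta\Psi(N)\Big\}\ll\Psi(N)^{-c},
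$$
where $c>0$ and the implied constant depend only on $\eta$, $\cI$ and $\cJ$.
\end{thm}

For an interval of length $h$ near $X$, the method of~\cite{mr} studies a Dirichlet polynomial of length $X$ at frequencies up to $X/h$. The factor $1/h$ is what makes it affordable to split off a prime factor. In our problem, with $q_n\asymp X$ and $\psi_n\asymp\psi$, the frequencies extend to $X/\psi$, which is at least $X$ and may be nearly $X^2$. We recover the loss from the polynomial $\sum_nw_nq_n^{it}$, for which no useful pointwise bound exists. Its mean square against another Dirichlet polynomial is governed by the overlaps of approximation sets, and these sets are asymptotically independent on average. The factorization scheme, and the $L^1$ treatment of exceptional frequencies by means of two large prime factors, are adapted from~\cite{mr} and~\cite{mr2} respectively.

Section~\ref{sec2} derives Theorem~\ref{th1} and Corollary~\ref{cor} from Theorem~\ref{th2}. In Section~\ref{sec3} we prove the overlap estimate and the resulting mean value theorem. Section~\ref{sec4} splits the denominators into light and heavy blocks, and reduces Theorem~\ref{th2} to one proposition for each type. After some preparation in Section~\ref{sec5}, the light blocks are treated in Section~\ref{sec6} and the heavy blocks in Sections~\ref{sec7}--\ref{sec9}.

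Implied constants may depend on $\cI$ and $\cJ$ throughout. We write $\chi_n(\alpha)$ for the indicator of the condition $q_n\alpha\in\psi_n\cJ+\mathbb{Z}$, so that $|S_n|\le\chi_n$. The Fourier transform is $\widehat K(t)=\int K(u)e^{-itu}\dd u$.

\section{Proof of Theorem 1 and Corollary 2}\label{sec2}

Assume Theorem~\ref{th2}. We prove Theorem~\ref{th1} with $f$ replaced by functions $f_n$ as in Theorem~\ref{th2}, by the usual subsequence argument (cf.\ \cite[Section 2]{abh}). Fix $\cI$ and $0<\eta<1$, and let $N_k$ be minimal with $\Psi(N_k)\ge(1+\eta)^k$. Let $S_n^*$ denote $S_n$ for the function $f_n=1$. By Theorem~\ref{th2} and the Borel--Cantelli lemma, for almost all $\alpha\in\cI$ and all large $k$,
$$
\Big|\sum_{n\le N_k}w_nZ_n\Big|\le\eta\Psi(N_k)\qquad\text{and}\qquad\Big|\sum_{n\le N_k}(S_n^*-\psi_n)\Big|\le\eta\Psi(N_k).
$$
Since $|Z_n|\le S_n^*+\psi_n$, it follows that
$$
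\sum_{N_k<n\le N_{k+1}}|Z_n|\le2\big(\Psi(N_{k+1})-\Psi(N_k)\big)+2\eta\Psi(N_{k+1})\ll\eta\Psi(N_k)+1 .
$$
Hence $\limsup_N\Psi(N)^{-1}|\sum_{n\le N}w_nZ_n|\ll\eta$. Countably many choices of $\eta$ and $\cI$ give Theorem~\ref{th1}.

For the corollary, let $s$ be an integer so large that the numbers $q_n=\lfloor sa_n\rfloor$ are positive and distinct. Theorem~\ref{th1} with $\cJ=[0,1)$ and $\psi_n=1$ gives the first claim with $\lfloor\alpha q_n/s\rfloor$ in place of $\lfloor\alpha a_n\rfloor$. These two integers agree unless $\{\alpha q_n/s\}>1-\alpha/s$. By Weyl's theorem, for almost all $\alpha$ this happens on a set of $n$ of density at most $\alpha/s$. Now let $s\to\infty$.

For the second claim we argue in the same way, taking for $f_n$ the indicator of the $2^{k/u'}$-smooth integers, where $k=\lfloor\log_2q_n\rfloor$ and $u'>1$ is rational. Then $M_{f_n}(q_n)\to\rho(u')$. Letting $u'$ approach $u$ from both sides completes the proof, since $\rho$ is continuous.

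\section{The overlap estimate}\label{sec3}

From now on $q_1,\dots,q_N$ are distinct positive integers, $|w_n|\le 1$, and
$$
G=\exp\big(\tfrac1{100}\sqrt{\log N}\big).
$$
Bondarenko and Seip~\cite{bs} proved that for any $k\ge100$ distinct positive integers $n_1,\dots,n_k$,
$$
\sum_{i,j\le k}\frac{\gcd(n_i,n_j)}{\sqrt{n_in_j}}\ll k\exp\bigg(C\sqrt{\frac{\log k\,\log\log\log k}{\log\log k}}\bigg)
$$
with an absolute constant $C$. This implies that for all $x_n\ge0$,
\begin{equation}\label{gcd}
\sum_{n,n'\le N}x_nx_{n'}\frac{\gcd(q_n,q_{n'})}{\sqrt{q_nq_{n'}}}\ll G\sum_{n\le N}x_n^2 .
\end{equation}
Indeed, the quadratic form is positive semidefinite, so its square root satisfies the triangle inequality. If $\sum x_n^2=1$, we may therefore treat separately the coordinates below $1/N$, which contribute at most $1$, and the $O(\log 2N)$ dyadic classes of the others.

\begin{lemma}[Overlap estimate]\label{overlap}
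Let $B\subseteq\{1,\dots,N\}$. For $n\in B$, let $h_n(\alpha)$ be the indicator of the condition that $q_n\alpha$ lies in a given arc of $\mathbb{R}/\mathbb{Z}$ of length $\ell_n$. Then
$$
\int_0^1\Big|\sum_{n\in B}(h_n(\alpha)-\ell_n)\Big|^2\dd\alpha\ll G\sum_{n\in B}\ell_n .
$$
\end{lemma}

\begin{proof}
Let $d=\gcd(q_n,q_{n'})$. The support of $h_n$ consists of the points $\alpha=(k+y)/q_n$, where $y$ lies in the $n$th arc and $k$ runs modulo $q_n$. For fixed $y$, the numbers $q_{n'}\alpha$ run $d$ times through $q_n/d$ equally spaced points modulo one. Hence $\int_0^1h_nh_{n'}=\ell_n\ell_{n'}+O(\ell_nd/q_n)$. We exchange $n$ and $n'$ and take the geometric mean of the two error bounds, obtaining
$$
\int_0^1h_nh_{n'}\dd\alpha=\ell_n\ell_{n'}+O\bigg(\sqrt{\ell_n\ell_{n'}}\,\frac{d}{\sqrt{q_nq_{n'}}}\bigg).
$$
The claim follows from \eqref{gcd}.
\end{proof}

The next lemma plays the role which the shortness of the interval plays in~\cite{mr}. Heath-Brown~\cite{hb} proved a mean value theorem of a similar shape. His bound contains an arbitrarily small power of $T$, which we cannot afford, since $T$ is not bounded in terms of $N$.

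\begin{lemma}\label{smv}
Let $\emptyset\ne B\subseteq\{1,\dots,N\}$, assume that $q_n\in[X,2X]$ for $n\in B$, and put
\begin{equation}\label{Adef}
A(t)=\frac1{|B|}\sum_{n\in B}w_nq_n^{it}.
\end{equation}
If $M\ge1$, $T>32M$, and $|b_m|\le1$ is supported on $[M,8M]$, then
$$
\int_{-T}^T\Big|A(t)\sum_m\frac{b_m}{m^{1+it}}\Big|^2\dd t\ll\frac1M\sum_m|b_m|+\Big(1+\frac XM\Big)\frac{GT}{M|B|}.
$$
\end{lemma}

\begin{proof}
Gallagher's lemma \cite[Lemma 1]{gallagher} gives
$$
\int_{-T}^T\Big|\sum_\nu c_\nu e^{i\nu t}\Big|^2\dd t\ll\int_{\mathbb{R}}\Big(T\sum_{|\nu-u|\le1/T}|c_\nu|\Big)^2\dd u
$$
for any finite set of real frequencies $\nu$. Our integral is therefore $\ll\int_0^\infty g(\alpha)^2\dd\alpha/\alpha$, where
$$
g(\alpha)=\frac T{M|B|}\sum_{n\in B}\ \sum_{m:\ |\log(q_n\alpha/m)|\le1/T}|b_m| .
$$
The function $g$ is supported on $[M/(4X),16M/X]$, and $\int g\dd\alpha/\alpha=2M^{-1}\sum|b_m|$.

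Put $\ell=32M/T<1$. Every term in $g$ satisfies $|q_n\alpha-m|\le\ell/2$, so
$$
g(\alpha)\le\frac{32}{\ell|B|}\,\#\{n\in B:\|q_n\alpha\|\le\ell/2\}=:32+r(\alpha).
$$
The function $r$ has period one, and $\int_0^1r^2\ll G/(\ell|B|)$ by Lemma~\ref{overlap}. Now $g^2\le32g+g|r|$ implies $g^2\le64g+r^2$. Integrating this over the support of $g$ against $\mathrm{d}\alpha/\alpha$ proves the lemma.
\end{proof}

\section{Second moment bounds}\label{sec4}

We adopt the hypotheses of Theorem~\ref{th2} and write $\Psi=\Psi(N)$. By \eqref{growth},
\begin{equation}\label{sizes}
G\le\Psi^{1/100}\qquad\text{and}\qquad\log N\le(\log\Psi)^2 .
\end{equation}
Let $\eps>0$ be small, with $1+\eps=2^{1/s}$ for an integer $s$. We always assume that $\Psi$ is large in terms of $\eps$, $\cI$ and $\cJ$. Implied constants depend on $\eps$ only where a subscript says so. The letter $c$ denotes a positive constant depending on $\eps$, not always the same.

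A \emph{block} is a set of the form
\begin{equation}\label{block}
B=\{n\le N:\ X\le q_n<(1+\eps)X,\ \ \psi\le\psi_n<(1+\eps)\psi\},
\end{equation}
where $X$ and $\psi$ are integral powers of $1+\eps$. The blocks partition $\{1,\dots,N\}$, and $f_n$ is the same function for all $n$ in a block. The \emph{mass} of a set $B$ of indices is $\Psi_B=\sum_{n\in B}\psi_n$. We call a block \emph{heavy} if $\Psi_B\ge\Psi^{1/2}$, and \emph{light} otherwise. Let $\cL$ be the union of the light blocks.

\begin{prop}\label{light}
We have
$$
\int_\cI\Big|\sum_{n\in\cL}w_nZ_n(\alpha)\Big|^2\dd\alpha\ll\Psi^{2-1/1000}.
$$
\end{prop}

\begin{prop}\label{heavy}
For every heavy block $B$ there is a function $E_B\ge0$ with $\int_\cI E_B^2\ll_\eps\Psi^{-c}$ such that
$$
\Big|\sum_{n\in B}w_nZ_n(\alpha)\Big|\le\big(O(\eps)+E_B(\alpha)\big)\Psi_B\qquad\text{for all }\alpha\in\cI .
$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th2}]
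Choose $\eps$ so that the term $O(\eps)$ in Proposition~\ref{heavy} is at most $\eta/2$. The theorem is trivial for bounded $\Psi$. For large $\Psi$ we have
$$
\Big|\sum_{n\le N}w_nZ_n\Big|\le\frac{\eta\Psi}2+\Big|\sum_{n\in\cL}w_nZ_n\Big|+\sum_{B\text{ heavy}}\Psi_BE_B .
$$
By the two propositions and Minkowski's inequality, the last two terms have norm $\ll_\eps\Psi^{1-c}$ in $L^2(\cI)$. Chebyshev's inequality finishes the proof.
\end{proof}

\section{Multiplicative functions and Dirichlet polynomials: basic estimates}\label{sec5}

We shall use the mean value theorems
\begin{align}
\int_{-T}^T\Big|\sum_mb_mm^{-it}\Big|^2\dd t&\ll\sum_m(T+m)|b_m|^2,\label{mvt}\\
\sum_{t\in\cT}\Big|\sum_{m\le M}b_mm^{-it}\Big|^2&\ll(T+M)\log(2M)\sum_{m\le M}|b_m|^2,\label{dmvt}
\end{align}
where $\cT\subset[-T,T]$ is $1$-separated; see \cite{mv} and \cite[Theorem 9.4]{ik}. The following lemma collects the results that we quote from~\cite{mr}.

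\begin{lemma}[Matom\"aki--Radziwi\l\l]\label{mrfacts}
Let $f:\mathbb{N}\to[-1,1]$ be multiplicative, let $C\ge2$, and let $x$ be large in terms of $C$. The following estimates hold uniformly in $f$.
\begin{enumerate}[a)]
\item If $x/C\le y\le Cx$ and $h=x/(\log x)^{1/6}$, then
$$
\frac1h\sum_{y<m\le y+h}f(m)=M_f(x)+O_C\big((\log x)^{-1/21}\big).
$$
\item If $3\le h\le x/C$, then
$$
\frac1x\int_{x/C}^{Cx}\Big|\frac1h\sum_{y<m\le y+h}f(m)-M_f(x)\Big|^2\dd y\ll_C(\log h)^{-1/100}.
$$
\item If $(\log x)^{1/20}\le|t|\le x^{10}$, then $\sum_{x<m\le2x}f(m)m^{-1-it}\ll(\log x)^{-1/20}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Lemma 4]{mr}, the mean of $f$ on $[y,y+h]$ differs from its mean on $[X,2X]$ by $O((\log X)^{-1/20})$ whenever $X\le y\le2X$ and $X/(\log X)^{1/5}\le h\le X$. Applying this $O_C(\log\log x)$ times shows that the mean on $[X,2X]$ is $M_f(x)+O_C((\log x)^{-1/21})$ for $x/C\le X\le Cx$, and a) follows. Given this, b) is \cite[Theorem 1]{mr} with $\delta=(\log h)^{-1/200}$. Part c) is Hal\'asz's theorem \cite[Lemma 1]{mr} with truncation parameter $\frac12(\log x)^{1/20}$. Here one uses \cite[Lemma 2]{mr}, by which the squared pretentious distance between $f$ and $m^{i\tau}$ is at least $(1/12-o(1))\log\log x$ for $1\le|\tau|\le x^{11}$.
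\end{proof}

We also need a Hal\'asz--Montgomery inequality for primes with no logarithmic loss. Such inequalities appear in \cite{mr,mr2}; we include a proof of the version used here.

\begin{lemma}\label{hmlemma}
For every $C\ge1$ there is $\kappa=\kappa(C)\in(0,1)$ with the following property. Let $P$ be large, let $|b_p|\le1$, and let $\cU\subset[-P^C,P^C]$ be a measurable set covered by at most $P^\kappa$ unit intervals. Then
$$
\int_\cU\Big|\sum_{P<p\le2P}\frac{b_p}{p^{1+it}}\Big|^2\dd t\ll_C\frac1{(\log P)^2}.
$$
\end{lemma}

\begin{proof}
It suffices to bound the corresponding sum over a $1$-separated set $\cT\subset[-P^C,P^C]$ of $O(P^\kappa)$ points. Fix a smooth function $\phi\ge\one_{[1,2]}$ of compact support in $(0,\infty)$. There is $\delta=\delta(C)\in(0,1/2)$ such that
$$
\sum_m\phi(m/M)m^{it}=M^{1+it}\int\phi(y)y^{it}\dd y+O_C(M^{1-\delta})\qquad(|t|\le M^{3C}).
$$
For $|t|\le M^{1/2}$ this is Euler summation. For larger $|t|$ the integral is negligible, and the sum is bounded by the Weyl--van der Corput estimates \cite[Chapter 8]{ik}.

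Let $\nu(m)=\sum_{d\mid m}\xi_d\ge0$ be an upper bound sieve of level $P^{\delta/4}$, with $\xi_1=1$, $|\xi_d|\le1$ and $\sum\xi_d/d\ll_C1/\log P$; see \cite[Chapter 6]{ik}. Then $\nu(p)=1$ for $p>P$. Taking $M=P/d$ above, we get for $|t|\le2P^C$
$$
\sum_m\nu(m)\phi(m/P)m^{it}\ll_C\frac P{(1+t^2)\log P}+P^{1-\delta/2}.
$$
We majorize the primes by $\nu(m)\phi(m/P)$ and expand the square. This gives, for arbitrary complex numbers $z_t$,
$$
\sum_{P<p\le2P}\Big|\sum_{t\in\cT}z_tp^{it}\Big|^2\ll_C\Big(\frac P{\log P}+|\cT|P^{1-\delta/2}\Big)\sum_{t\in\cT}|z_t|^2 .
$$
The claim follows by duality with $\kappa=\delta/4$, since $\sum_{P<p\le2P}p^{-2}\ll1/(P\log P)$.
\end{proof}

\section{Light blocks}\label{sec6}

Here we prove Proposition~\ref{light}. The point is that most pairs of light denominators have very different sizes. Norms in this section are those of $L^2(\cI)$.

The indices with $\psi_n\le1/N$ have total mass at most $1$. The remaining indices with $q_n$ in a given dyadic interval lie in $O_\eps(\log N)$ blocks. By \eqref{sizes}, the light indices in any dyadic interval thus have mass at most $\Psi^{3/5}$. Put $\Lambda=\lceil\Psi^{1/5}\rceil$ and
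$$
\cL_i=\{n\in\cL:\ 2^{i\Lambda}\le q_n<2^{(i+1)\Lambda}\},\qquad U_i=\one_\cI\sum_{n\in\cL_i}w_nZ_n,\qquad V_i=\sum_{i'\le i-2}U_{i'} .
$$
Each $\cL_i$ has mass $O(\Psi^{4/5})$. Since $|Z_n|\le\chi_n+\psi_n$, Lemma~\ref{overlap} gives $\|\sum_{n\in B}|Z_n|\|^2\ll\Psi_B^2+G\Psi_B$ for every set $B$ of indices. Hence $\sum_i\|U_i\|^2\ll\Psi^{9/5}$ and $\|V_i\|\ll\Psi$, and
\begin{equation}\label{far}
\Big\|\sum_iU_i\Big\|^2\ll\Psi^{9/5}+\sum_{i\ge2}\sum_{n\in\cL_i}\Big|\int V_iZ_n\dd\alpha\Big| .
\end{equation}

Let $i\ge2$ and $n\in\cL_i$. Put $\Delta=2^{-(i-1/2)\Lambda}$ and $\widetilde Z_n(\alpha)=\Delta^{-1}\int_\alpha^{\alpha+\Delta}Z_n$. The step function $V_i$ has total variation $O(N2^{(i-1)\Lambda})$, and $|Z_n|\le2$. Moving the average onto $V_i$, we find that
$$
\int V_i\,(Z_n-\widetilde Z_n)\dd\alpha\ll\Delta N2^{(i-1)\Lambda}=N2^{-\Lambda/2}.
$$
Each $m$ contributes to $S_n$ on an interval of length $\psi_n/q_n$, at distance $O(1/q_n)$ from $m/q_n$. With $h=q_n\Delta\ge2^{\Lambda/2}$ we therefore have
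$$
\widetilde Z_n(\alpha)=\psi_n\Big(\frac1h\sum_{q_n\alpha<m\le q_n\alpha+h}f_n(m)-M_{f_n}(q_n)+O\Big(\frac1h\Big)\Big).
$$
Lemma~\ref{mrfacts} b) yields $\|\widetilde Z_n\|\ll\psi_n\Lambda^{-1/200}$. By the Cauchy--Schwarz inequality and \eqref{sizes}, the double sum in \eqref{far} is
$$
\ll\Psi^2\Lambda^{-1/200}+N^22^{-\Lambda/2}\ll\Psi^{2-1/1000}.
$$
This proves Proposition~\ref{light}.

\section{Heavy blocks: three technical lemmas}\label{sec7}

We now express the contribution of a heavy block as a Fourier integral, state three lemmas about this integral, and deduce Proposition~\ref{heavy} from them.

Fix a heavy block $B$ as in \eqref{block}, and let $f$ be the common value of the $f_n$, $n\in B$. Note that
\begin{equation}\label{heavysizes}
\psi|B|\ge\tfrac12\Psi^{1/2}\qquad\text{and}\qquad\max(\Psi^{1/2},1/\psi)\le|B|\le\min(N,X).
\end{equation}
Since $\cI$ is covered by $O_\eps(1)$ intervals $[\alpha_0,(1+\eps)\alpha_0]$ with $\alpha_0\in\cI$, we may restrict $\alpha$ to one of them. Put
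$$
Y=\alpha_0X,\qquad T=Y/\psi,\qquad T_0=(\log X)^{1/15},\qquad T_1=\Psi^{1/20}T\le X^3 .
$$
Let $A(t)$ be as in \eqref{Adef}. Suppose that $1\le x\le\Psi^{1/20}$, that $T'\ge T_1$, and that $b_m\ll1$ is supported on $[Y/(2x),4Y/x]$. Then Lemma~\ref{smv}, together with \eqref{sizes} and \eqref{heavysizes}, gives
\begin{equation}\label{star}
\int_{-T'}^{T'}\Big|A(t)\sum_m\frac{b_m}{m^{1+it}}\Big|^2\dd t\ll\frac xY\sum_m|b_m|+x^2\Psi^{-2/5}\,\frac{T'}{T_1}.
\end{equation}

Next we specify the numerators with a typical factorization. Let $L_1=\eps^5\log\Psi$ and $L_{j+1}=L_j^3$. Let $J$ be the largest $j$ with $L_j\le\sqrt{\log X}$, or $J=1$ if there is none. Then
\begin{equation}\label{Jbounds}
L_J\ge(\log X)^{1/6}\qquad\text{and}\qquad2^J\ll\log\log X .
\end{equation}
Let $\cP_1,\dots,\cP_J,\cP_{J+1},\cP_{J+2}$ be the sets of primes in the pairwise disjoint intervals
$$
\big(e^{L_j},e^{j^2L_j/\eps}\big]\quad(1\le j\le J),\qquad\big(X^{\eps^2},X^{\eps}\big],\qquad\big(X^{\eps^3},X^{\eps^2}\big],
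$$
in this order. Write $\omega_j(m)$ for the number of primes in $\cP_j$ dividing $m$, and let $\cS$ be the set of $m$ with $\omega_j(m)\ge1$ for all $j\le J+2$. By the upper bound sieve and Mertens' theorem, for $y>0$ and $h\ge X^{1/2}$,
\begin{equation}\label{sieve}
\#\{m\in(y,y+h]:\ m\notin\cS\}\ll h\Big(2\eps+\sum_{j\le J}\frac\eps{j^2}\Big)\ll\eps h .
\end{equation}

If $n\in B$ and $u=T\log(q_n\alpha/m)$ is bounded, then $q_n\alpha-m=\psi_n(u+O(\eps))$. Hence there is a smooth function $K:\mathbb{R}\to[0,1]$, supported in $\cJ$ and depending only on $\eps$ and $\cJ$, such that $\widehat K(0)=1+O(\eps)$ and
\begin{equation}\label{minorant}
K\big(T\log(q_n\alpha/m)\big)\ne0\quad\Longrightarrow\quad q_n\alpha-m\in\psi_n\cJ .
\end{equation}
Fix a smooth function $\Phi$ supported on $[1/2,2]$ with $\Phi(y)=y$ on $[3/4,3/2]$, and define
$$
F(\alpha)=\frac1{\psi|B|}\sum_{n\in B}w_n\sum_{m\in\cS}f(m)K\Big(T\log\frac{q_n\alpha}m\Big),\qquad D(t)=\sum_{m\in\cS}\frac{f(m)\Phi(m/Y)}{m^{1+it}} .
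$$
Every $m$ which contributes to $F$ satisfies $\Phi(m/Y)/m=1/Y$. Since $Y=\psi T$, Fourier inversion gives
\begin{equation}\label{fourier}
F(\alpha)=\frac1{2\pi}\int_{\mathbb{R}}\widehat K(t/T)A(t)D(t)\alpha^{it}\dd t .
\end{equation}

Fix a Schwartz function $K_0$ with $\one_{[-1,1]}\le\widehat K_0\le\one_{[-2,2]}$. With $\kappa$ from Lemma~\ref{hmlemma}, put
$$
\gamma=\frac{\eps^3\kappa(3/\eps^3)}{10}.
$$
We call a measurable set $\cU\subset[-T_1,T_1]$ \emph{thin} if it is covered by at most $X^{10\gamma}$ unit intervals.

\begin{lemma}\label{low}
We have
$$
\frac1{2\pi}\int_{\mathbb{R}}\widehat K_0(t/T_0)\widehat K(t/T)A(t)D(t)\alpha^{it}\dd t=A(0)M_f(X)+O(\eps).
$$
\end{lemma}

\begin{lemma}\label{thin}
There is a decomposition $D=D^*+E^*$ such that $\int_{-T_1}^{T_1}|AE^*|^2\dd t\ll\Psi^{-c}$, and such that for every thin set $\cU$,
$$
\int_{\cU\setminus[-T_0,T_0]}|D^*(t)|\dd t\ll_\eps(\log X)^{-1/25}.
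$$
\end{lemma}

\begin{lemma}\label{bulk}
There is a thin set $\cU$ such that
$$
\int_{[-T_1,T_1]\setminus\cU}|A(t)D(t)|^2\dd t\ll_\eps\Psi^{-c}.
$$
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{heavy}]
By \eqref{star} with $x=1$ and the bound $\widehat K(t)\ll_\eps1/|t|$,
\begin{equation}\label{tail}
\int_{|t|>T_1}|\widehat K(t/T)A(t)D(t)|^2\dd t\ll_\eps\sum_{k\ge0}\big(2^k\Psi^{1/20}\big)^{-2}2^k\ll\Psi^{-1/10}.
\end{equation}
Take $\cU$ from Lemma~\ref{bulk}, and insert in \eqref{fourier} the decomposition
$$
D=\widehat K_0(t/T_0)D+\big(1-\widehat K_0(t/T_0)\big)\one_\cU D^*+\big(1-\widehat K_0(t/T_0)\big)\big(\one_\cU E^*+\one_{\mathbb{R}\setminus\cU}D\big).
$$
The first term is evaluated in Lemma~\ref{low}. The second contributes $O(\eps)$ for every $\alpha$ by Lemma~\ref{thin}, because $|A|\le1$ and $|\widehat K|\le1$. To the third we apply Plancherel's theorem in the variable $\log\alpha$, with Lemmas~\ref{thin} and~\ref{bulk} and \eqref{tail}. Thus
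\begin{equation}\label{Fasymp}
F(\alpha)=A(0)M_f(X)+O(\eps)+E(\alpha),\qquad\int_\cI|E|^2\ll_\eps\Psi^{-c}.
\end{equation}

Let $F_1$ denote the function $F$ in the case $f=1$ and $w_n=1$. By \eqref{minorant},
$$
\Big|\frac1{\psi|B|}\sum_{n\in B}w_nS_n(\alpha)-F(\alpha)\Big|\le\frac1{\psi|B|}\sum_{n\in B}\chi_n(\alpha)-F_1(\alpha).
$$
Each of the two terms on the right equals $1+O(\eps)$, up to a function of mean square $\ll_\eps\Psi^{-c}$. For the first this is Lemma~\ref{overlap}, and for the second it is \eqref{Fasymp}. Finally,
$$
\frac1{\psi|B|}\sum_{n\in B}w_n\psi_nM_f(q_n)=A(0)M_f(X)+O(\eps).
$$
Since $\psi|B|\le\Psi_B$, the proposition follows.
\end{proof}

\section{Proof of Lemmas~\ref{low} and~\ref{thin}}\label{sec8}

\begin{proof}[Proof of Lemma~\ref{low}]
As $D\ll1$, replacing $\widehat K(t/T)$ by $\widehat K(0)$ costs $O(T_0^2/T)$. It is therefore enough to show that for $y=q_n\alpha=(1+O(\eps))Y$,
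$$
\frac1{2\pi}\int_{\mathbb{R}}\widehat K_0(t/T_0)D(t)y^{it}\dd t=M_f(X)+O(\eps).
$$
The left-hand side equals $\sum_{m\in\cS}f(m)k(m)$, where
$$
k(v)=\frac{\Phi(v/Y)}v\,T_0K_0\Big(T_0\log\frac yv\Big).
$$
The function $k$ is supported on $[Y/2,2Y]$ and has total variation $O(T_0/Y)$. Moreover $\int|k|\ll1$ and $\int k=\Phi(y/Y)+O(1/T_0)=1+O(\eps)$.

Cover the support by consecutive intervals of length $h=X/(\log X)^{1/6}$, and replace $k$ by its mean on each. The total error is $O(hT_0/Y)=O(\eps)$. On each interval, the sum of $f(m)$ over $m\in\cS$ is $h(M_f(X)+O(\eps))$ by Lemma~\ref{mrfacts} a) and \eqref{sieve}. Summation over the intervals proves the claim.
\end{proof}

We shall use Ramar\'e's identity in the following form. If $m$ is not divisible by the square of a prime in $\cP_j$, then
\begin{equation}\label{ramare}
f(m)\one_\cS(m)=\sum_{\substack{m=pr\\ p\in\cP_j}}f(p)c_j(r),\qquad c_j(r)=\frac{f(r)}{\omega_j(r)+1}\prod_{i\ne j}\one_{\omega_i(r)\ge1}.
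\end{equation}
For every $m$, the absolute values of the terms on the right have sum at most $1$, since $\omega_j(m/p)+1\ge\omega_j(m)$.

\begin{proof}[Proof of Lemma~\ref{thin}]
We extract one prime from each of the two top ranges. Define
$$
D^*(t)=\sum_{p\in\cP_{J+1}}\sum_{p'\in\cP_{J+2}}\sum_r\frac{f(p)f(p')c^*(r)\Phi(pp'r/Y)}{(pp'r)^{1+it}},
$$
where
$$
c^*(r)=\frac{f(r)}{(\omega_{J+1}(r)+1)(\omega_{J+2}(r)+1)}\prod_{j\le J}\big(1-\one_{\omega_j(r)=0}\big).
$$
As in \eqref{ramare}, the difference $E^*=D-D^*$ has the form $\sum b_mm^{-1-it}$ with $b_m\ll1$, supported on those $m\in[Y/2,2Y]$ that are divisible by $p^2$ for some $p>X^{\eps^3}$. There are $O(YX^{-\eps^3})$ such $m$, so the bound for $E^*$ follows from \eqref{star} and \eqref{heavysizes}.

Split the two prime ranges into dyadic intervals $(P,2P]$ and $(P',2P']$ with $P,P'\ge X^{\eps^3}$. For given $P$ and $P'$ we may restrict $r$ to $(x,16x]$, where $x=Y/(8PP')\in[X^{1/2},X]$. Write $\Phi(y)=\int\sigma(\tau)y^{-i\tau}\dd\tau$ with a Schwartz function $\sigma$. Then
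$$
D^*(t)=\sum_{P,P'}\int_{\mathbb{R}}\sigma(\tau)Y^{i\tau}\,\Pi_P(t+\tau)\,\Pi'_{P'}(t+\tau)\,R_x(t+\tau)\dd\tau .
$$
Here $\Pi_P(t)$ and $\Pi'_{P'}(t)$ are the sums of $f(p)p^{-1-it}$ over the two pieces, and
$$
R_x(t)=\sum_{x<r\le16x}c^*(r)r^{-1-it}\ll1 .
$$

Since $1/(\omega+1)=\int_0^1z^\omega\dd z$, the function $c^*$ is a signed sum of $2^J$ averages of multiplicative functions with values in $[-1,1]$. If $T_0\le|t|\le T_1$ and $|\tau|\le T_0/2$, Lemma~\ref{mrfacts} c) thus gives $R_x(t+\tau)\ll2^J(\log X)^{-1/20}$. For the other $\tau$ we use $\int_{|\tau|>T_0/2}|\sigma|\ll1/T_0$.

By the choice of $\gamma$, Lemma~\ref{hmlemma} with $C=3/\eps^3$ applies to any thin set, and we may absorb $p^{-i\tau}$ into the coefficients. The Cauchy--Schwarz inequality gives
$$
\int_\cU|\Pi_P(t+\tau)\Pi'_{P'}(t+\tau)|\dd t\ll_\eps(\log X)^{-2}
$$
uniformly in $\tau$. There are $O((\log X)^2)$ pairs $(P,P')$, so the integral in the lemma is $\ll_\eps2^J(\log X)^{-1/20}+1/T_0$. By \eqref{Jbounds} this is sufficient.
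\end{proof}

\section{Small prime sums vs.\ high moments}\label{sec9}

It remains to prove Lemma~\ref{bulk}. As in~\cite{mr}, we sort the frequencies according to the first range $\cP_j$ in which all short prime sums are small. The first range is handled by \eqref{star}. In the later ranges we must absorb the factor $W=T_1/Y$ by which the range of integration exceeds the length of $D$. By \eqref{heavysizes} and \eqref{sizes},
\begin{equation}\label{W}
1\le W\le X^2\qquad\text{and}\qquad\log W\le2\log N\ll_\eps L_1^2 .
\end{equation}
The second bound is the reason for the choice $L_{j+1}=L_j^3$.

Put $\beta=\gamma\eps^2/20$ and
$$
\theta_j=\beta\Big(2-\frac1j\Big),\quad H_j=\exp\Big(\frac{\beta L_j}{20j^2}\Big)\quad(1\le j\le J),\qquad\theta_{J+1}=\gamma,\quad H_{J+1}=X^\beta .
$$
We have $j=L_j^{o(1)}$ as $\Psi\to\infty$, uniformly in $j$. The $H_j$ increase with $j$, and $\sum_{j\le J+1}H_j^{-1/2}\ll\Psi^{-c}$.

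For $j\le J+1$, split $\cP_j$ into at most $H_j^2$ pieces $\cP_j\cap(x,x(1+1/H_j)]$, starting from the lower endpoint of its range. For each piece let
$$
\Pi_{j,x}(t)=\sum_{\substack{p\in\cP_j\\ x<p\le x(1+1/H_j)}}\frac{f(p)}{p^{1+it}},\qquad R_{j,x}(t)=\sum_r\frac{c_j(r)\Phi(xr/Y)}{r^{1+it}} .
$$

\begin{lemma}\label{moment}
Let $2\le j\le J+1$, and let $x$ and $y$ be the left endpoints of pieces of $\cP_j$ and $\cP_{j-1}$ respectively. Let $\cT$ be the set of $t\in[-T_1,T_1]$ with $|\Pi_{j,x}(t)|\le x^{-\theta_j}$ and $|\Pi_{j-1,y}(t)|>y^{-\theta_{j-1}}$. Then
$$
\int_\cT|\Pi_{j,x}(t)R_{j,x}(t)|^2\dd t\ll H_j^{-20}.
$$
\end{lemma}

\begin{proof}
Let $\ell$ be the least integer with $y^\ell\ge xW$, so that $y^\ell\le xWy$. Write
$$
\Pi_{j-1,y}(t)^\ell R_{j,x}(t)=\sum_kb_kk^{-1-it}.
$$
The $b_k$ are supported on $[k_0,2^{\ell+2}k_0]$, where $k_0=y^\ell Y/(2x)\ge T_1/2$. They satisfy $b_k\ll\ell!\,g(k)$, where $g(k)$ is the number of divisors of $k$ composed of primes in $(y,2y]$. For $z\ge1$,
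$$
\sum_{k\le z}g(k)^2\le z\prod_{y<p\le2y}\Big(1+\frac3p+\frac5{p^2}+\cdots\Big)\ll z .
$$
Hence \eqref{mvt} gives
$$
\int_{-T_1}^{T_1}|\Pi_{j-1,y}^\ell R_{j,x}|^2\dd t\ll\sum_k\frac{|b_k|^2}k\ll(\ell+2)\,\ell!^2\ll\ell^{2\ell}.
$$
By the two inequalities defining $\cT$, the integral in the lemma is therefore
\begin{equation}\label{amplified}
\ll x^{-2\theta_j}y^{2\ell\theta_{j-1}}\ell^{2\ell}\le x^{-2\theta_j}(xWy)^{2\theta_{j-1}+2\log\ell/\log y}.
\end{equation}

Suppose first that $j\le J$. Then $\log x\ge L_j$, while $\log(Wy)\ll_\eps L_j^{2/3}$ by \eqref{W}. Also $\log\ell\ll\log L_j$ and $\log y\ge L_j^{1/3}$. Since $\theta_j-\theta_{j-1}\ge\beta/j^2$, the right-hand side of \eqref{amplified} is at most
$$
x^{-2\beta/j^2+O_\eps(L_j^{-1/4})}\le x^{-\beta/j^2}\le H_j^{-20}.
$$

Suppose now that $j=J+1$. Then $x\ge X^{\eps^2}$, $xWy\le X^4$ and $\theta_J<2\beta$. By \eqref{Jbounds}, $\log\ell/\log y=o(1)$. The right-hand side of \eqref{amplified} is thus at most
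$$
X^{-2\gamma\eps^2+16\beta+o(1)}=X^{-24\beta+o(1)}\le H_{J+1}^{-20}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{bulk}]
For $1\le j\le J+1$, let $\cT_j$ be the set of $t\in[-T_1,T_1]$ for which $j$ is the least index such that $|\Pi_{j,x}(t)|\le x^{-\theta_j}$ for all pieces of $\cP_j$. Let $\cU$ be the rest of $[-T_1,T_1]$.

We first show that $\cU$ is thin. For each $t\in\cU$ there is a piece with $|\Pi_{J+1,x}(t)|>x^{-\gamma}$. Fix $x$, and let $k\ll_\eps1$ be the least integer with $x^k\ge T_1$, so that $x^k\le X^4$. By \eqref{dmvt}, the sum of $|\Pi_{J+1,x}(t)|^{2k}$ over any $1$-separated subset of $[-T_1,T_1]$ is $\ll_\eps\log X$. Such a subset therefore contains $\ll_\eps X^{8\gamma}\log X$ points with $|\Pi_{J+1,x}(t)|>x^{-\gamma}$. There are at most $X^{2\beta}\le X^\gamma$ pieces, so $\cU$ is thin.

On $\cT_j$ we use the factorization
$$
D(t)=\sum_x\Pi_{j,x}(t)R_{j,x}(t)+E_j(t).
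$$
For $p$ in the piece starting at $x$ we have $\Phi(xr/Y)=\Phi(pr/Y)+O(1/H_j)$. By \eqref{ramare}, it follows that $E_j(t)=\sum b_mm^{-1-it}$ with $b_m\ll1$ supported on $[Y/2,4Y]$, and that $b_m\ll1/H_j$ unless $p^2\mid m$ for some $p\in\cP_j$. All primes in $\cP_j$ exceed $H_j$, so $\sum|b_m|\ll Y/H_j$. We apply \eqref{star} for $j=1$ and $j=J+1$, and \eqref{mvt} with \eqref{W} for the other $j$. This gives
$$
\int_{-T_1}^{T_1}|AE_j|^2\dd t\ll
\begin{cases}
H_j^{-1}+\Psi^{-2/5}&\text{if }j\in\{1,J+1\},\\
W/H_j\le H_j^{-1/2}&\text{if }2\le j\le J.
\end{cases}
$$

For $j=1$, every piece has $e^{L_1}\le x\le\Psi^{\eps^4}\le\Psi^{1/20}$. Thus $\int_{-T_1}^{T_1}|AR_{1,x}|^2\dd t\ll1$ by \eqref{star}, and the Cauchy--Schwarz inequality yields
$$
\int_{\cT_1}\Big|A\sum_x\Pi_{1,x}R_{1,x}\Big|^2\dd t\ll H_1^4e^{-2\beta L_1}=H_1^{-36}.
$$
For $j\ge2$, every $t\in\cT_j$ satisfies $|\Pi_{j-1,y}(t)|>y^{-\theta_{j-1}}$ for one of at most $H_{j-1}^2$ values of $y$. Using $|A|\le1$, the Cauchy--Schwarz inequality and Lemma~\ref{moment}, we obtain
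$$
\int_{\cT_j}\Big|A\sum_x\Pi_{j,x}R_{j,x}\Big|^2\dd t\ll H_j^4H_{j-1}^2H_j^{-20}\le H_j^{-14}.
$$
Altogether,
$$
\int_{[-T_1,T_1]\setminus\cU}|AD|^2\dd t\ll\Psi^{-2/5}+\sum_{j\le J+1}H_j^{-1/2}\ll\Psi^{-c}.
$$
This proves the lemma, and completes the proof of Theorem~\ref{th2}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abh} C. Aistleitner, B. Borda and M. Hauke, \emph{On the metric theory of approximations by reduced fractions: a quantitative Koukoulopoulos--Maynard theorem}, Compos. Math. 159 (2023), 207--231.

\bibitem{bs} A. Bondarenko and K. Seip, \emph{GCD sums and complete sets of square-free numbers}, Bull. Lond. Math. Soc. 47 (2015), 29--41.

\bibitem{ds} R. J. Duffin and A. C. Schaeffer, \emph{Khintchine's problem in metric Diophantine approximation}, Duke Math. J. 8 (1941), 243--255.

\bibitem{gallagher} P. X. Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. 11 (1970), 329--339.

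\bibitem{gn} A. M. G\"ulo\u{g}lu and C. W. Nevans, \emph{Sums with multiplicative functions over a Beatty sequence}, arXiv:0801.2796.

\bibitem{harman97} G. Harman, \emph{Metrical theorems on prime values of the integer parts of real sequences}, Proc. Lond. Math. Soc. 75 (1997), 481--496.

\bibitem{harman} G. Harman, \emph{Metric Number Theory}, Clarendon Press, Oxford, 1998.

\bibitem{hm} M. Hauke-Treuer and M. Munsch, \emph{Diophantine approximation with restricted denominators, metric gaps, and GCD sums of rough numbers}, arXiv:2611.41149.

\bibitem{hb} D. R. Heath-Brown, \emph{The differences between consecutive smooth numbers}, Acta Arith. 184 (2018), 267--285.

\bibitem{ik} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., Providence, 2004.

\bibitem{km} D. Koukoulopoulos and J. Maynard, \emph{On the Duffin--Schaeffer conjecture}, Ann. of Math. 192 (2020), 251--307.

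\bibitem{kmy} D. Koukoulopoulos, J. Maynard and D. Yang, \emph{An almost sharp quantitative version of the Duffin--Schaeffer conjecture}, arXiv:2404.14628.

\bibitem{mr} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016), 1015--1056.

\bibitem{mr2} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals II}, arXiv:2007.04290.

\bibitem{mv} H. L. Montgomery and R. C. Vaughan, \emph{Hilbert's inequality}, J. Lond. Math. Soc. (2) 8 (1974), 73--82.

\bibitem{rowe} P. Rowe, \emph{Metrical results on sums of squares and prime values of the integer parts of sequences}, Acta Arith. 118 (2005), 101--115.

\bibitem{tz} M. Technau and A. Zafeiropoulos, \emph{Metric results on summatory arithmetic functions on Beatty sets}, arXiv:1907.06050.

\bibitem{tw} J. Ter\"av\"ainen and A. Walker, \emph{On a Bohr set analogue of Chowla's conjecture}, arXiv:2303.12574.

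\bibitem{weyl} H. Weyl, \emph{\"Uber die Gleichverteilung von Zahlen mod.\ Eins}, Math. Ann. 77 (1916), 313--352.

\bibitem{wirsing} E. Wirsing, \emph{Das asymptotische Verhalten von Summen \"uber multiplikative Funktionen II}, Acta Math. Acad. Sci. Hungar. 18 (1967), 411--467.

\end{thebibliography}

\end{document}
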